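\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{The dual Frankel problem for K\"ahler manifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{pb}{Problem}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\newcommand{\Bp}{\mathbb{B}_+}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}

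\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of nonpositive sectional curvature with irreducible universal cover. We prove that either $X$ is locally symmetric of rank at least two, or its cotangent bundle is almost ample. This is the alternative proposed by Mok as a dual of the generalized Frankel conjecture. We also show that the alternative fails in every dimension $n\geq 3$, even for aspherical manifolds, if only the bisectional curvature is nonpositive.

More generally, on a projective manifold with a K\"ahler metric of nonpositive sectional curvature, the non-ample locus of the cotangent bundle is the union of the compact totally geodesic complex submanifolds of higher rank. The main step is to prove that the augmented base locus of the tautological line bundle is invariant under the geodesic flow.
\end{abstract}

\section{Introduction}

By Mok's solution of the generalized Frankel conjecture \cite{Mok88}, a compact K\"ahler manifold of nonnegative bisectional curvature with irreducible universal cover is either Hermitian symmetric of rank at least two or biholomorphic to a projective space. The second case is the one where the tangent bundle is ample. This article deals with the corresponding alternative in nonpositive curvature. Manifolds are connected and of positive dimension, and metrics are $C^\infty$.

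\subsection{Almost ampleness}

The cotangent bundle $\Omega_X$ of a projective manifold $X$ is called \emph{almost ample} (or Viehweg-big) if $\Sym^k\Omega_X\otimes A^{-1}$ is generically generated by its global sections for some ample line bundle $A$ and some $k>0$. Products do not have this property, and neither do locally symmetric varieties of rank at least two. The dual generalized Frankel conjecture of Mok \cite[Appendix IV]{Mok89} concerns the converse. We consider it in the following form.

\begin{pb}
Let $X$ be a nonpositively curved compact K\"ahler manifold whose universal cover is irreducible and is not symmetric of rank at least two. Is $\Omega_X$ almost ample?
\end{pb}

The wording is ours. The curvature hypothesis can refer to the bisectional curvature, which is the setting of Mok's appendix, or to the sectional curvature, for which Zheng \cite{Zhe96} studied the numerical form of the conclusion under the name of quasi-ampleness. We answer both questions, starting with the second.

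\begin{thm}\label{thm:frankel}
Let $X$ be a compact K\"ahler manifold of nonpositive sectional curvature. Suppose that its universal cover is an irreducible Riemannian manifold.

Then $X$ is projective, and exactly one of the following holds:
\begin{itemize}
\item $X$ is Hermitian locally symmetric of rank at least two,
\item $\Omega_X$ is almost ample.
\end{itemize}
\end{thm}

Several weaker positivity properties were known. The canonical bundle is ample when there is no Euclidean de Rham factor, by Zheng \cite{Zhe02} and Wu--Zheng \cite{WZ02} for real analytic metrics and by Liu \cite{Liu14} in general. Then $X$ is Kobayashi hyperbolic, by Zheng \cite{Zhe02} for surfaces and by Dong--Yu \cite{DY} in every dimension. Brunebarbe, Klingler and Totaro \cite{BKT13} proved that the tautological line bundle of $\Omega_X$ is big if the bisectional curvature is nonpositive and the holomorphic sectional curvature is negative at one point. All these properties are shared by products of hyperbolic curves, so they do not detect the alternative above. For rigidity results on borderline cases and on surfaces, see \cite{YZ93,Zhe95}.

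\bigskip

For the bisectional curvature, the answer is negative.

\begin{thm}\label{thm:example}
Let $n\geq3$. There exists an aspherical projective manifold $X$ of dimension $n$ such that:
\begin{itemize}
\item $X$ has a K\"ahler metric of nonpositive bisectional curvature, negative holomorphic sectional curvature and negative Ricci curvature,
\item no K\"ahler metric on $X$ has a reducible or symmetric universal cover,
\item $\Omega_X$ is not almost ample.
\end{itemize}
\end{thm}

\subsection{The non-ample locus}

For a vector bundle $F$, we denote by $P(F)$ the bundle of \emph{lines} in $F$. Let $X$ be a projective manifold, let $\pi:P:=P(T_X)\to X$ be the projection and let $L:=\mathcal O_P(1)$, so that $\pi_*L=\Omega_X$. Let $\Bp\subset P$ be the augmented base locus of $L$, that is, the stable base locus of $L^k\otimes A^{-1}$ for $A$ ample on $P$ and $k\gg1$. We call $\pi(\Bp)$ the \emph{non-ample locus} of $\Omega_X$. It is empty if and only if $\Omega_X$ is ample, and it differs from $X$ if and only if $\Omega_X$ is almost ample (see \cite{BKK15}).

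Recall that the \emph{rank} of a geodesic is the real dimension of the space of parallel Jacobi fields along it. The rank of a nonpositively curved manifold is the minimum of the ranks of its geodesics. Theorem \ref{thm:frankel} is a consequence of the following description.

\begin{thm}\label{thm:locus}
Let $X$ be a projective manifold with a K\"ahler metric of nonpositive sectional curvature.

Then $\pi(\Bp)$ is the union of the images of the totally geodesic holomorphic immersions $Y\to X$, where $Y$ is a compact complex manifold of rank at least two for the induced metric. Every irreducible component of $\pi(\Bp)$ is such an image. In particular, $\Omega_X$ is almost ample if and only if $X$ has rank one.
\end{thm}

\begin{cor}\label{cor:ample}
Let $X$ be a compact K\"ahler manifold of nonpositive sectional curvature. Suppose that $\pi_1(X)$ does not contain $\Z^2$ (for instance, it is Gromov hyperbolic). Then $\Omega_X$ is ample.
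\end{cor}

\begin{rems}
\begin{itemize}
\item By Theorem \ref{thm:locus}, there are only finitely many maximal compact immersed totally geodesic complex submanifolds of higher rank in $X$.
\item A flat elliptic curve has rank two, and it is the only kind of curve that can occur as $Y$. A surface of rank one is hyperbolic by \cite{Liu14} and \cite[Theorem 2]{Zhe02}, so its cotangent bundle is ample.
\end{itemize}
\end{rems}

The link between the algebraic set $\Bp$ and Riemannian geometry is the next statement.

\begin{thm}\label{thm:flow}
Let $X$ be a projective manifold with a K\"ahler metric of nonpositive sectional curvature. Let $c:\R\to X$ be a nonconstant geodesic with $[c'(0)]\in\Bp$.

Then $[c'(t)]\in\Bp$ for every $t\in\R$, and $c$ has rank at least two.
\end{thm}

\subsection{Outline of the proofs}

A point of $\Bp$ lies on curves $C$ whose degree $L\cdot C$ is arbitrarily small compared with their multiplicity at that point. In Section \ref{sec:flow}, we move these curves by the geodesic flow. The flow is not holomorphic, but we show that its antiholomorphic energy along $C$ is bounded by a constant times $L\cdot C$. This comes from Gronwall's lemma and from a version of Lichnerowicz's observation \cite{Lic70} that the difference of the holomorphic and antiholomorphic energies is a homotopy invariant. Theorem \ref{thm:flow} follows.

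In Section \ref{sec:inv}, we study subvarieties of $P$ that are invariant under the geodesic flow. An integral formula, related to the Pestov identity \cite{PS88} and to the formula behind Mok's metric rigidity theorem \cite{Mok87}, shows that their fibers are preserved by the curvature endomorphisms. With the Bianchi identity and Simons's theorem on holonomy systems, we deduce that they are parallel when the Ricci tensor is nondegenerate somewhere.

In Section \ref{sec:proofs}, we conclude with the Berger--Simons theorem, as Mok does in \cite{Mok88} and Ballmann in \cite{Bal85}. Section \ref{sec:example} proves Theorem \ref{thm:example} with fiber products of Kodaira fibrations.

\section{Curvature and augmented base locus}

In this section, we fix the notation and collect some standard facts. Unless otherwise stated, $X$ is a projective manifold of dimension $n$ with a K\"ahler metric of nonpositive sectional curvature.

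\subsection{Curvature}

We identify the holomorphic tangent bundle $T=T_X$ with the real tangent bundle. The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in the first variable, and its real part is the Riemannian metric. In holomorphic coordinates, we put $g_{j\bar k}=\langle\partial_j,\partial_k\rangle$ and $\omega=i\sum g_{j\bar k}\,dz^j\wedge d\bar z^k$. The Chern curvature is given by
\[R(\partial_j,\bar\partial_l)\partial_k=-\sum_r\frac{\partial\Gamma^r_{jk}}{\partial\bar z^l}\,\partial_r.\]
The tensor $R(u,\bar y,v,\bar w):=\langle R(u,\bar y)v,w\rangle$ is symmetric in $(u,v)$ and in $(y,w)$, and its conjugate is $R(y,\bar u,w,\bar v)$. The Riemannian curvature endomorphisms are $R(u,\bar y)-R(y,\bar u)$. For $v,y\in T_x$, let
\[S_vy:=-R(v,\bar v)y,\qquad B_vy:=R(v,\bar y)v.\]
Then $S_v$ is Hermitian, $B_v$ is antilinear and symmetric for the Riemannian metric, and the Jacobi equation along a geodesic of velocity $v$ is
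\begin{equation}\label{eq:jacobi}
J''=S_vJ+B_vJ.
\end{equation}
Nonpositive bisectional curvature means that $S_v\geq0$ for every $v$. The Ricci endomorphism is $-\sum S_{e_j}$ for any unitary basis $(e_j)$, so in that case its kernel is contained in the kernel of every $S_v$. Our stronger hypothesis gives the following inequality.

\begin{lem}\label{lem:sec}
For all $v,y\in T_x$, we have $S_v\geq0$ and $|B_vy|^2\leq2\|S_v\|\langle S_vy,y\rangle$.
\end{lem}

\begin{proof}
The real symmetric operator $S_v+B_v$ is nonnegative. Conjugating it by $i$ shows that $S_v-B_v$ is nonnegative too. Thus $0\leq S_v\pm B_v\leq2S_v$, and
\[|(S_v\pm B_v)y|^2\leq2\|S_v\|\operatorname{Re}\langle(S_v\pm B_v)y,y\rangle.\]
Add these two inequalities.
\end{proof}

The connection identifies the tangent space of the total space $T$ at $v\in T_x$ with $T_x\oplus T_x$ (horizontal and vertical parts). This identification is complex linear. The geodesic flow $\phi_t$ on $T$ is generated by the vector field $v\mapsto(v,0)$. Let $\rho(v):=|v|^2$, and consider on $T\setminus0$ the exact forms
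\[\kappa:=\ddb\rho,\qquad\lambda:=\ddb\log\rho.\]
For a real $2$-form $\sigma$, we write $\sigma[\xi]:=\frac12\sigma(\xi,i\xi)$. At a unit vector $v$, a computation in normal coordinates gives
\begin{equation}\label{eq:forms}
\kappa[(y,z)]=|z|^2+\langle S_vy,y\rangle,\qquad\lambda[(y,z)]=\kappa[(y,z)]-|\langle z,v\rangle|^2.
\end{equation}
The form $\lambda$ descends to a semipositive form on $P$ which represents $2\pi c_1(L)$. In particular, $L$ is nef.

\subsection{Null subvarieties}

An irreducible subvariety $Z\subset P$ of positive dimension is \emph{null} if $L^{\dim Z}\cdot Z=0$. Since $\lambda\geq0$, this means that the restriction of $\lambda$ to $Z^{\reg}$ is everywhere degenerate.

\begin{thm}[{Nakamaye \cite{Nak00}, see \cite[10.3.5 and 10.3.6]{Laz04}}]\label{thm:nak}
The set $\Bp$ is the union of the null subvarieties, and its irreducible components are null.
\end{thm}

This includes the case where $L$ is not big, in which $\Bp=P$ is null.

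\begin{lem}\label{lem:bp}
Let $z\in P$.
\begin{enumerate}
\item If $z\in\Bp$, then $\inf_C L\cdot C/\mult_zC=0$, where $C$ runs over the irreducible curves through $z$.
\item If $z\notin\Bp$, there is a smooth function $\psi$ on $P$ such that $\lambda+\ddb\psi$ is semipositive on $P$ and positive definite at $z$.
\end{enumerate}
\end{lem}

\begin{proof}
The infimum is the Seshadri constant of the nef line bundle $L$ at $z$. It is at most $(L^{\dim Z}\cdot Z/\mult_zZ)^{1/\dim Z}$ for every irreducible $Z\ni z$ of positive dimension \cite[5.1.5 and 5.1.9]{Laz04}. Taking $Z$ null gives the first point.

If $z\notin\Bp$, there are $k>0$, an ample $A$ and a section $s$ of $L^k\otimes A^{-1}$ with $s(z)\neq0$. Equip $A$ with a metric of positive curvature, and let $\varphi:=\frac1k\log|s|^2$. Then $\lambda+\ddb\varphi>0$ where $s\neq0$. Take for $\psi$ a regularized maximum of $\varphi$ and of a sufficiently negative constant.
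\end{proof}

\subsection{Flows and analytic sets}

\begin{lem}\label{lem:tangent}
Let $W$ be an irreducible closed analytic subset of a complex manifold $M$. Let $D\subsetneq W$ be a closed analytic subset containing the singular locus. If a complete smooth real vector field on $M$ is tangent to $W\setminus D$, then its flow preserves $W$.
\end{lem}

\begin{proof}
Let $k:=\dim_\C W$. The union of the orbits that meet $D$ is a countable union of smooth images of manifolds of real dimension at most $2k-1$. So it has zero $2k$-dimensional Hausdorff measure, and the points of $W$ whose orbit avoids $D$ are dense in $W$. For such a point, the set of times at which the orbit is in $W$ is closed, and it is open by tangency. We conclude by continuity.
\end{proof}

\section{Invariance under the geodesic flow}\label{sec:flow}

In this section, we establish an energy estimate for curves in $P$, and deduce Theorem \ref{thm:flow} from it.

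\subsection{Integration over curves}

Let $U\subset T$ be the unit sphere bundle. It is a principal circle bundle over $P$, with generator $V=(0,iv)$. The form $\theta:=\operatorname{Im}\partial\log\rho$ satisfies $\theta(V)=1$ and $d\theta=\lambda$. Its kernel on $U$ is the complex vector bundle
\[H_v:=\{(y,z):\langle z,v\rangle=0\},\]
and the projection $H_v\to T_{P,[v]}$ is a complex linear isomorphism.

Let $C\subset P$ be an irreducible curve, let $\tilde C$ be its normalization and let $\hat C:=\tilde C\times_PU$. This is a closed real threefold, which we orient by $\theta\wedge i\,ds\wedge d\bar s$, where $s$ is a local coordinate on $\tilde C$. At a point of $\hat C$, let $\xi\in H$ be the lift of the image of $\partial/\partial s$ in $T_P$. For a continuous function $Q$ on $H$ such that $Q(a\xi)=|a|^2Q(\xi)$ for $a\in\C$, we put
\[I_C(Q):=\int_{\hat C}Q(\xi)\,\theta\wedge i\,ds\wedge d\bar s.\]
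The integrand does not depend on $s$. For a real $2$-form $\sigma$ on $U$, we have $I_C(\sigma[\xi])=\int_{\hat C}\theta\wedge\sigma$.

\begin{lem}\label{lem:stokes}
For every smooth real $1$-form $\chi$ on $U$, we have
\[|I_C(d\chi[\xi])|\leq4\pi^2\sup_U|\chi(V)|\;L\cdot C.\]
\end{lem}

\begin{proof}
By Stokes's formula, $\int_{\hat C}\theta\wedge d\chi=\int_{\hat C}\lambda\wedge\chi=\int_{\hat C}\chi(V)\,\theta\wedge\lambda$. The form $\theta\wedge\lambda$ is nonnegative on $\hat C$, and its integral is $4\pi^2L\cdot C$.
\end{proof}

\begin{lem}\label{lem:crit}
Let $Q$ be a continuous semipositive Hermitian form on the bundle $H$. Suppose there is a constant $K$ such that $I_C(Q)\leq K\,L\cdot C$ for every irreducible curve $C$. Then $Q$ is degenerate at every $v\in U$ with $[v]\in\Bp$.
\end{lem}

\begin{proof}
Suppose that $Q$ is positive definite at $v$. Integrating $Q$ along the circles gives a continuous semipositive $(1,1)$-form on $P$, positive definite near $[v]$, whose integral over $C$ is $I_C(Q)$. By Lelong's lower bound for the area of a curve in a ball, there is $\varepsilon>0$ such that $I_C(Q)\geq\varepsilon\mult_{[v]}C$ for every $C$. By Lemma \ref{lem:bp}, $[v]\notin\Bp$.
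\end{proof}

\subsection{The energy estimate}

For $\xi\in H_v$, let $J_\xi$ be the Jacobi field along the geodesic of initial velocity $v$ with $(J_\xi(0),J_\xi'(0))=\xi$. Then $d\phi_t(\xi)=(J_\xi(t),J'_\xi(t))$. Define
\[p:=\tfrac12(J_\xi-iJ_{i\xi}),\qquad q:=\tfrac12(J_\xi+iJ_{i\xi}).\]
The maps $\Phi_t^+\xi:=(p(t),p'(t))$ and $\Phi_t^-\xi:=(q(t),q'(t))$ are the complex linear and the antilinear parts of $d\phi_t$. We have $q(0)=q'(0)=0$, and (\ref{eq:jacobi}) gives
\begin{equation}\label{eq:q}
q''=Sq+Bp,
\end{equation}
where $S$ and $B$ are evaluated at $\phi_t(v)$.

\begin{prop}\label{prop:energy}
Let $\tau>0$. Let $\sigma$ be a smooth exact semipositive $(1,1)$-form on $T\setminus0$. There is a constant $K$ such that, for every irreducible curve $C\subset P$ and every $t\in[-\tau,\tau]$,
\[I_C\big(\sigma[\Phi_t^+\xi]+|\Phi_t^-\xi|^2\big)\leq K\,L\cdot C.\]
\end{prop}

\begin{proof}
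The constants $K_j$ below depend neither on $C$ nor on $t\in[-\tau,\tau]$. Let
\[e(t):=I_C(|\Phi_t^-\xi|^2)=I_C(|q(t)|^2+|q'(t)|^2).\]
Since $\sigma$ has type $(1,1)$, we have $(\phi_t^*\sigma)[\xi]=\sigma[\Phi_t^+\xi]-\sigma[\Phi_t^-\xi]$. Write $\sigma=d\chi$ and apply Lemma \ref{lem:stokes} to $\phi_t^*\chi$. As $U$ is compact and preserved by the flow, we obtain
\begin{equation}\label{eq:plus}
I_C(\sigma[\Phi_t^+\xi])\leq K_1\big(e(t)+L\cdot C\big).
\end{equation}
The same argument applies to $\kappa$. In view of (\ref{eq:forms}), it gives
\[I_C(\langle Sp,p\rangle)\leq K_2\big(e(t)+L\cdot C\big).\]
By (\ref{eq:q}) and Lemma \ref{lem:sec}, we have the pointwise bound
\begin{align*}
\Big|\frac{d}{dt}\big(|q|^2+|q'|^2\big)\Big|&\leq2|q'|\big(|q|+|Sq|+|Bp|\big)\\
&\leq K_3\big(|q|^2+|q'|^2+\langle Sp,p\rangle\big).
\end{align*}
Therefore $|e'(t)|\leq K_4(e(t)+L\cdot C)$. Since $e(0)=0$, Gronwall's lemma gives $e(t)\leq K_5\,L\cdot C$. Together with (\ref{eq:plus}), this is the desired estimate.
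\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
We can suppose that $v:=c'(0)$ is a unit vector. Assume that $[\phi_t(v)]\notin\Bp$ for some $t$. Let $\psi$ be given by Lemma \ref{lem:bp} at this point, and let $\sigma:=\kappa+\lambda+\ddb\psi$ on $T\setminus0$. This form is exact and semipositive. It is positive definite at $\phi_t(v)$, because there the kernel of $\lambda+\ddb\psi$ is the radial complex line, on which $\kappa$ is positive. As $d\phi_t=\Phi_t^++\Phi_t^-$ is injective, the Hermitian form $\sigma[\Phi_t^+\xi]+|\Phi_t^-\xi|^2$ is positive definite on $H_v$. This contradicts Proposition \ref{prop:energy} and Lemma \ref{lem:crit}.

For the statement on the rank, consider
\[Q_\tau(\xi):=\int_{-\tau}^\tau\big(|p'|^2+|q'|^2\big)\,dt.\]
By Proposition \ref{prop:energy} with $\sigma=\kappa$, Lemma \ref{lem:crit} applies to $Q_\tau$. So the kernel of $Q_\tau$ on $H_v$ is nonzero for every $\tau$. These kernels decrease with $\tau$, hence they have a nonzero vector $\xi$ in common. Then $J_\xi$ and $J_{i\xi}$ are parallel on $\R$. In particular $\xi=(y,0)$ with $y\neq0$, and their initial values $y$ and $iy$ are independent over $\R$.
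\end{proof}

\section{Geodesic subvarieties}\label{sec:inv}

In this section, we study the following class of subvarieties.

\begin{defi}
An irreducible subvariety $Z\subset P$ is \emph{geodesic} if the generator of the geodesic flow is tangent to the regular part of its cone $\hat Z\subset T\setminus0$.
\end{defi}

Every irreducible component of $\Bp$ is geodesic. Indeed, Theorem \ref{thm:flow} gives the tangency at the regular points that lie on no other component, and these points are dense.

Fix a geodesic subvariety $Z$. Let $Y:=\pi(Z)$, $m:=\dim Y$ and $d:=\dim Z-m$. We equip $Y^{\reg}$ with the induced metric, and denote by $T_Y$, $R^Y$ and $\II$ its tangent bundle, its curvature and its second fundamental form. The Gauss equation
\begin{equation}\label{eq:gauss}
R^Y(u,\bar y,v,\bar w)=R(u,\bar y,v,\bar w)-\langle\II(u,v),\II(y,w)\rangle
\end{equation}
shows that $Y^{\reg}$ has nonpositive bisectional curvature.

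Let $Z^\circ$ be the dense Zariski open set of regular points of $Z$ above $Y^{\reg}$ at which $Z\to Y$ is a submersion. Let $v\in\hat Z^\circ$ lie above $x$. Denote by $A_v\subset T_x$ the tangent space at $v$ of the fiber $\hat Z^\circ_x$. It has dimension $d+1$ and contains $v$. There is a unique complex linear map $\beta_v:T_{Y,x}\to T_x/A_v$ such that
\[T_{\hat Z,v}=\{(u,z):u\in T_{Y,x},\ z\equiv\beta_v(u)\bmod A_v\}.\]
Since $\hat Z$ is a cone, $A_{av}=A_v$ and $\beta_{av}=a\beta_v$ for $a\in\C^*$. Since $(v,0)$ is tangent to $\hat Z$, we have
\[v\in T_{Y,x},\qquad\beta_v(v)=0.\]
Thus $\hat Z^\circ\subset T_Y$ and $A_v\subset T_{Y,x}$. Let $N_v$ be the orthogonal complement of $A_v$ in $T_{Y,x}$. If we identify $T_x/A_v$ with $N_v\oplus T_{Y,x}^\perp$, then
\[\beta_v=b_v+\II(\cdot,v)\qquad\text{with }b_v:T_{Y,x}\to N_v\subset T_{Y,x}.\]

\subsection{An integral formula}

\begin{prop}\label{prop:integral}
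For every $v\in\hat Z^\circ$, we have
\[S_v(N_v)=0,\qquad\beta_v(A_v)=0,\qquad\II(\cdot,v)=0.\]
\end{prop}

\begin{proof}
If $m=1$, then $T_{Y,x}=A_v=\C v$ and everything follows from $\beta_v(v)=0$. Suppose $m\geq2$. On $T\setminus0$, define
\[\alpha:=\sum g_{j\bar k}\,\bar v^k\,dz^j,\qquad\eta:=\frac{i\,\alpha\wedge\bar\alpha}{\rho},\qquad\gamma:=\bar\partial\alpha-\bar\partial\log\rho\wedge\alpha.\]
These forms are globally defined, and $\eta$ descends to $P$. The K\"ahler condition gives $\partial\alpha=0$. Hence $\bar\partial\eta=i\gamma\wedge\bar\alpha/\rho$, $\partial\gamma=i\lambda\wedge\alpha$ and $\partial(\bar\alpha/\rho)=\bar\gamma/\rho$. It follows that
\[-\ddb\eta=\lambda\wedge\eta+\gamma\wedge\bar\gamma/\rho.\]
As the current of integration on $Z$ is closed, we obtain
\begin{equation}\label{eq:int}
\int_{Z^\circ}\big(\lambda\wedge\eta+\gamma\wedge\bar\gamma/\rho\big)\wedge\frac{\lambda^d}{d!}\wedge\frac{\omega^{m-2}}{(m-2)!}=0.
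\end{equation}

We compute the density of the integrand with respect to the volume form $d\mu:=\lambda^d\wedge\omega^m/(d!\,m!)$ of $Z^\circ$, which has finite mass. Let $v\in\hat Z_x^\circ$ be a unit vector. Choose a unitary basis $e_0=v,e_1,\dots,e_{n-1}$ of $T_x$ such that $e_0,\dots,e_d$ span $A_v$ and $e_0,\dots,e_{m-1}$ span $T_{Y,x}$. Take the corresponding normal coordinates $z^j$ and fiber coordinates $v^j$, and use the chart $v^0=1$ of $P$.

The forms $dz^0,\dots,dz^{m-1},dv^1,\dots,dv^d$ are a basis of the cotangent space of $Z$ at $[v]$. On $T_{Z,[v]}$, we have $dz^j=0$ for $j\geq m$, and $dv^k=\sum_j\beta^k_j\,dz^j$ for $k>d$, where $(\beta_j^k)$ is the matrix of $\beta_v$. Therefore
\begin{gather*}
\eta=i\,dz^0\wedge d\bar z^0,\qquad
\lambda=i\sum_{a=1}^d dv^a\wedge d\bar v^a+i\sum_{j,k<m}G_{jk}\,dz^j\wedge d\bar z^k,\\
\bar\gamma=\bar\gamma_1+\bar\gamma_2,\qquad
\bar\gamma_1=\sum_{a=1}^d dv^a\wedge d\bar z^a,\qquad
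\bar\gamma_2=\sum_{j<m}\ \sum_{d<k<m}\beta_j^k\,dz^j\wedge d\bar z^k,
\end{gather*}
where $G_{jk}=\langle S_ve_j,e_k\rangle+\langle\beta_ve_j,\beta_ve_k\rangle$. If $\sigma_1,\sigma_2$ are $(1,1)$-forms on $T_{Y,x}$ with matrices $M_1,M_2$ in the basis $i\,dz^j\wedge d\bar z^k$, then
\[\sigma_1\wedge\sigma_2\wedge\frac{\omega^{m-2}}{(m-2)!}=(\tr M_1\tr M_2-\tr M_1M_2)\,\frac{\omega^m}{m!}.\]
So the contributions to the density are
\begin{align*}
&(d+1)(\tr G-G_{00})&&\text{from }\lambda\wedge\eta,\\
&-\sum_{a=1}^d(\tr G-G_{aa})&&\text{from }\gamma_1\wedge\bar\gamma_1,\\
&|\tr b_v|^2-|b_v|^2&&\text{from }\gamma_2\wedge\bar\gamma_2,
\end{align*}
with Hilbert--Schmidt norms. In the second line, only the diagonal terms $-(i\,dv^a\wedge d\bar v^a)\wedge(i\,dz^a\wedge d\bar z^a)$ of $\gamma_1\wedge\bar\gamma_1$ contribute. The mixed terms $\gamma_1\wedge\bar\gamma_2$ and $\gamma_2\wedge\bar\gamma_1$ have odd degree in the $dv^a,d\bar v^a$, and contribute nothing.

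Put $s_j:=\langle S_ve_j,e_j\rangle\geq0$. Using $\beta_ve_0=0$ and $|\beta_v|^2=|b_v|^2+|\II(\cdot,v)|^2$, we find that the density is $F_1+F_2$, with
\begin{align*}
F_1&=2\sum_{a=1}^ds_a-d\,s_0,\\
F_2&=\sum_{d<j<m}s_j+\sum_{a=1}^d|\beta_ve_a|^2+|\II(\cdot,v)|^2+|\tr b_v|^2.
\end{align*}

We claim that the bounded function $F_1$ has integral zero. This is clear if $d=0$. If $d>0$, consider the smooth function $h([w]):=-R(w,\bar w,w,\bar w)/|w|^4$ on $P(T_x)$. For $1\leq a\leq d$, the symmetries of $R$ give
\[\frac{\partial^2}{\partial t\,\partial\bar t}\Big|_{t=0}h([v+te_a])=4s_a-2s_0.\]
Hence, on $Z_x^\circ$,
\[\ddb h\wedge\frac{\lambda^{d-1}}{(d-1)!}=2F_1\,\frac{\lambda^d}{d!}.\]
For general $x\in Y$, the fiber $Z_x$ has pure dimension $d$ and $Z_x^\circ$ is dense in it. So this form has integral zero on $Z_x^\circ$, and the claim follows from Fubini's theorem.

Now (\ref{eq:int}) reads $\int F_2\,d\mu=0$. As $F_2$ is continuous and is a sum of nonnegative terms, all these terms vanish everywhere. Finally, $s_j=0$ implies $S_ve_j=0$ because $S_v\geq0$.
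\end{proof}

\begin{lem}\label{lem:curv}
For every $v\in\hat Z_x^\circ$ and all $u,y\in T_{Y,x}$, we have $R^Y(u,\bar y)v\in A_v$.
\end{lem}

\begin{proof}
Let $w\in N_v$ and $a\in A_v$. Choose a holomorphic arc $v(t)$ in $\hat Z_x^\circ$ with $v(0)=v$ and $v'(0)=a$. The spaces $A_{v(t)}$ vary holomorphically, so $w$ extends to an antiholomorphic arc $w(t)\in N_{v(t)}$. By Proposition \ref{prop:integral}, $R(v(t),\overline{v(t)})w(t)=0$. Applying $\partial/\partial t$, we get $R(a,\bar v)w=0$.

Next, we have $\langle S_wv,v\rangle=\langle S_vw,w\rangle=0$. By Lemma \ref{lem:sec}, $R(w,\bar v)w=B_wv=0$. This holds for every $w\in N_v$, so by polarization $R(w',\bar v)w=0$ for all $w,w'\in N_v$.

Since $T_{Y,x}=A_v\oplus N_v$, we have shown that $R(y,\bar v)w=0$. By the symmetries of $R$, this gives $R(u,\bar y,v,\bar w)=0$. As $\II(u,v)=0$, equation (\ref{eq:gauss}) shows that $R^Y(u,\bar y)v$ is orthogonal to $N_v$.
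\end{proof}

\subsection{Parallelism}

\begin{prop}\label{prop:parallel}
Suppose that the Ricci tensor of $Y^{\reg}$ is nondegenerate at some point. Then $\beta_v=0$ for every $v\in\hat Z^\circ$.
\end{prop}

\begin{proof}
Since $\II(\cdot,v)=0$, the map $\beta_v$ takes its values in $T_{Y,x}/A_v$ and can be computed with the connection of $Y^{\reg}$. We work in the total space $T_Y$, and in this proof $R$ and $\Gamma$ refer to $Y^{\reg}$.

\bigskip

\emph{Step 1: $\beta$ is holomorphic.} In local coordinates, consider the vector fields of type $(1,0)$
\[D_j:=\frac{\partial}{\partial z^j}-\sum_{k,r}\Gamma^r_{jk}v^k\frac{\partial}{\partial v^r},\qquad
V_f:=\sum_r(fv)^r\frac{\partial}{\partial v^r},\]
where $f$ is an endomorphism of $T_Y$. Put $R_{j\bar l}:=R(\partial_j,\bar\partial_l)$. The vertical vectors identify the normal bundle of $\hat Z^\circ$ with the bundle of fibers $T_{Y,x}/A_v$, and the class of the horizontal lift $D_j$ in it is $-\beta(\partial_j)$. The coefficients of $D_j$ are holomorphic in $v$, and $\partial D_j/\partial\bar z^l=V_{R_{j\bar l}}$ is tangent to $\hat Z^\circ$ by Lemma \ref{lem:curv}. So $\beta$ is holomorphic.

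The manifold $\hat Z^\circ$ is connected and has dense image in $Y$. Hence it suffices to prove that $\beta_v=0$ when $v$ lies above a point $x$ where the Ricci tensor is nondegenerate. We fix such a point $x$ and put $E:=T_{Y,x}$.

\bigskip

\emph{Step 2: the Bianchi identity.} Let $\g\subset\End_\C(E)$ be the complex Lie algebra generated by the $R(u,\bar y)$. For $f\in\g$, the field $V_f$ is tangent to $\hat Z_x^\circ$ by Lemma \ref{lem:curv}. So for $v\in\hat Z_x^\circ$ and small $t$, we have $e^{tf}v\in\hat Z_x^\circ$ and $e^{tf}A_v=A_{e^{tf}v}$. We can thus define the Lie derivative
\[(\mathcal L_f\beta)_v:=\frac{d}{dt}\Big|_{t=0}e^{-tf}\circ\beta_{e^{tf}v}\circ e^{tf}\ :\ E\longrightarrow E/A_v.\]
It is complex linear in $f$, and the elements $f$ for which it vanishes on a given open subset of $\hat Z_x^\circ$ form a Lie subalgebra of $\g$.

Near a point of $\hat Z_x^\circ$, let $\zeta_k$ be a vertical holomorphic vector field on $T_Y$ that represents $\beta(\partial_k)$ along $\hat Z^\circ$. Then
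\[(\mathcal L_f\beta)(\partial_k)\equiv[V_f,\zeta_k]+\beta(f\partial_k)\mod A.\]
We have $[D_j,D_k]=0$, since the curvature has type $(1,1)$. Differentiating with respect to $\bar z^l$ gives $[V_{R_{j\bar l}},D_k]=[V_{R_{k\bar l}},D_j]$. The fields $V_{R_{j\bar l}}$ and $D_k+\zeta_k$ are tangent to $\hat Z^\circ$, and so is their bracket. Therefore
\[[V_{R_{j\bar l}},\zeta_k]\equiv[V_{R_{k\bar l}},\zeta_j]\mod A.\]
These are brackets of vertical fields, so they can be computed in the fiber $E$. As $R_{j\bar l}\partial_k=R_{k\bar l}\partial_j$, we obtain
\[(\mathcal L_{R(u,\bar y)}\beta)_v(u')=(\mathcal L_{R(u',\bar y)}\beta)_v(u)\qquad\text{for all }u,u',y\in E.\]
By Proposition \ref{prop:integral}, $\beta$ vanishes on $A$. Hence so does $\mathcal L_f\beta$ for every $f\in\g$. Taking $u$ in $A_v$, we conclude that
\begin{equation}\label{eq:lie}
(\mathcal L_{R(a,\bar y)}\beta)_v=0\qquad\text{for all }v\in\hat Z_x^\circ,\ a\in A_v,\ y\in E.
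\end{equation}

\bigskip

\emph{Step 3: decomposition of $E$.} Let $\kk\subset\mathfrak u(E)$ be the real Lie algebra generated by the Riemannian curvature endomorphisms at $x$. Its complex span is $\g$. Write $E=\bigoplus_rE_r$ as an orthogonal sum of irreducible real $\kk$-modules. The pair symmetry and the first Bianchi identity show that the curvature tensor is the direct sum of its restrictions $R_r$ to the $E_r$. So $\kk=\bigoplus_r\kk_r$, where $\kk_r$ is generated by the values of $R_r$ and acts only on $E_r$. Each $R_r$ is nonzero by the choice of $x$. Hence $E_r=\kk_rE$ is a complex subspace. Let $\g_r$ be the complex span of $\kk_r$.

By Simons's theorem \cite{Sim62}, an irreducible holonomy system is transitive or symmetric. This means that, for each $r$, the connected group with Lie algebra $\kk_r$ is transitive on the unit sphere of $E_r$, or $R_r$ is the curvature tensor of an irreducible symmetric space with holonomy algebra $\kk_r$. In the latter case, that space is Hermitian. It is of noncompact type because of the sign of the bisectional curvature.

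\bigskip

\emph{Step 4: conclusion.} Fix $v=\sum v_r\in\hat Z_x^\circ$. We look for elements $f_r\in\g_r$ such that
\begin{equation}\label{eq:fr}
f_rv=v_r,\qquad f_r(E)\subset A_v,\qquad(\mathcal L_{f_r}\beta)_v=0.
\end{equation}
If $v_r=0$, take $f_r=0$. Suppose $v_r\neq0$.

In the transitive case, $\kk_rv$ is a real hyperplane of $E_r$, so $E_r=\g_rv\subset A_v$. The same holds at the points of $\hat Z_x^\circ$ near $v$. By (\ref{eq:lie}), $\mathcal L_f\beta$ vanishes on a neighborhood of $v$ for every $f=R(a,\bar y)$ with $a,y\in E_r$. These elements generate $\g_r$. So any $f_r\in\g_r$ with $f_rv=v_r$ satisfies (\ref{eq:fr}).

In the symmetric case, $v_r$ is tangent to a totally geodesic polydisc, by the polydisc theorem \cite[Chapter 5]{Mok89}. So $v_r=\sum_j w_j$, where $R(w_j,\bar w_j)w_j=-c_jw_j$ with $c_j>0$, and $R(w_j,\bar w_k)w_l=0$ unless $j=k=l$. Let $y:=-\sum_jw_j/c_j$ and $f_r:=R(v,\bar y)$. Then $f_rv=v_r$. For $u\in E$, we have $f_ru=R(u,\bar y)v\in A_v$ by Lemma \ref{lem:curv}. The last condition of (\ref{eq:fr}) is (\ref{eq:lie}) with $a=v$.

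Let $f:=\sum f_r$. Then $e^{tf}v=e^tv$, and $e^{tf}$ induces the identity of $E/A_v$. Since $\beta_v$ vanishes on $A_v$, we get
\[0=(\mathcal L_f\beta)_v=\frac{d}{dt}\Big|_{t=0}\beta_{e^tv}=\beta_v.\qedhere\]
\end{proof}

\section{Rank and positivity}\label{sec:proofs}

In this section, we first treat the components of $\Bp$ that dominate $X$, and then the other ones.

\subsection{Dominant components}

The next lemma is essentially due to Mok \cite[Chapter 6 and Appendix IV]{Mok89}. For locally symmetric varieties, Rapion \cite{Rap26} combines the same degeneracy with Nakamaye's theorem to determine the augmented base loci of the bundles of forms of every degree.

\begin{lem}\label{lem:span}
Let $X$ be a projective manifold with a K\"ahler metric of arbitrary curvature. Suppose that its universal cover is reducible, or is an irreducible symmetric space of noncompact type and of rank at least two. Then for every $x\in X$, the lines of $T_x$ that belong to a null subvariety of $P$ span $T_x$.
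\end{lem}

\begin{proof}
Formula (\ref{eq:forms}) holds without any curvature assumption. It shows that if $S_vw=0$, then the horizontal lift of $w$ is in the kernel of $\lambda$ at $[v]$. Moreover, a subvariety on which $\lambda$ is everywhere degenerate is null.

If there is a Euclidean de Rham factor, it follows that $P$ is null. If there is none and the universal cover is reducible, then after a finite \'etale cover we have $T=T_1\oplus T_2$, with $T_1$ and $T_2$ nonzero parallel complex subbundles. The horizontal lifts of $T_2$ are tangent to $P(T_1)$ and lie in the kernel of $\lambda$. So $P(T_1)$ is null, and so is $P(T_2)$. Their images under the covering are null too.

In the irreducible symmetric case, consider Mok's characteristic bundle, whose fiber at $x$ is the closed orbit of the complexified isotropy group in $P(T_x)$. It is a compact complex submanifold of $P$, invariant under parallel transport, and $\ker S_v\neq0$ at each of its points \cite[Chapter 6]{Mok89}. Hence it is null. Its fibers span the tangent spaces by irreducibility.
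\end{proof}

We return to our standing hypothesis on $X$. We use the rank rigidity theorem of Ballmann \cite{Bal85} and Burns--Spatzier \cite{BS87}: a compact manifold of nonpositive sectional curvature has rank at least two if and only if its universal cover is reducible or symmetric of rank at least two.

\begin{prop}\label{prop:dominant}
We have $\pi(\Bp)=X$ if and only if $X$ has rank at least two.
\end{prop}

\begin{proof}
If the rank is at least two, apply rank rigidity, Lemma \ref{lem:span} and Theorem \ref{thm:nak}.

Conversely, let $Z$ be an irreducible component of $\Bp$ with $\pi(Z)=X$. If $Z=P$, every geodesic has rank at least two by Theorem \ref{thm:flow}. Otherwise $P$ is not null, so $\lambda$ is positive definite at some point $[v]$. Then $S_v>0$, and the Ricci tensor is negative definite at $\pi([v])$. By Proposition \ref{prop:parallel}, the horizontal lift of every smooth vector field of $X$ is tangent to $\hat Z^\circ$. By Lemma \ref{lem:tangent}, $\hat Z$ is invariant under parallel transport.

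A general fiber $Z_x$ is a nonempty proper closed subset of $P(T_x)$. So the holonomy group is not transitive on the unit sphere. By the theorems of de Rham and Berger--Simons \cite{Sim62}, the universal cover is reducible or symmetric of rank at least two.
\end{proof}

\subsection{Components of the non-ample locus}

Let $Y$ be an irreducible component of $\pi(\Bp)$. It has positive dimension, because $L$ is ample on the fibers of $\pi$. Choose a projective resolution $\nu:Y'\to Y$ that is an isomorphism over $Y^{\reg}$ and on which the Gauss map extends. Then $T_Y$ extends to a subbundle $F\subset\nu^*T$.

\begin{lem}\label{lem:totgeod}
The submanifold $Y^{\reg}$ is totally geodesic.
\end{lem}

\begin{proof}
Every null subvariety $Z'$ with $\pi(Z')=Y$ lies in a component $Z$ of $\Bp$, and $\pi(Z)=Y$ by maximality of $Y$. So Proposition \ref{prop:integral} and the density of $Z^\circ$ give the following fact.

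\medskip
$(*)$ If $Z'$ is null and $\pi(Z')=Y$, then every $[v]\in Z'$ above $Y^{\reg}$ satisfies $v\in T_Y$ and $\II(\cdot,v)=0$.
\medskip

Note that the restriction of $\lambda$ to $P(T_Y)$ is given by formula (\ref{eq:forms}) for the K\"ahler manifold $Y^{\reg}$. If the Ricci tensor of $Y^{\reg}$ is degenerate everywhere, so is this restriction. Then the image of $P(F)$ in $P$ is null, and $(*)$ gives $\II=0$.

Otherwise, take a component $Z$ of $\Bp$ with $\pi(Z)=Y$. By Proposition \ref{prop:parallel}, it satisfies $\beta=0$. Let $W_x$ be the linear span of $\hat Z_x$. Over a dense Zariski open subset $Y^\circ\subset Y^{\reg}$, these spaces form a nonzero holomorphic subbundle $W\subset T_Y$, and $W_x$ is spanned by $\hat Z_x^\circ$. At a point of $\hat Z_x^\circ$, all the horizontal vectors of $T_Y$ are tangent to $\hat Z$, hence to $W$. So the second fundamental form of $W$ in $T_Y$ vanishes on a spanning set, and $W$ is parallel. By $(*)$, we have $\II(\cdot,W)=0$.

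It remains to consider the orthogonal complement $W^\perp$ of $W$ in $T_Y$, which we can suppose nonzero. The orthogonal projector onto $W^\perp$ is parallel, hence holomorphic, and it is bounded. So it extends to a holomorphic idempotent endomorphism of $F$, whose image is a subbundle $F'\subset F$. For $u\in W_x$ and $w\in W_x^\perp$, we have
\[R^Y(w,\bar w)u=R^Y(u,\bar w)w\in W_x\cap W_x^\perp=0.\]
Thus the horizontal lifts of $W$, which are tangent to $P(W^\perp)$, lie in the kernel of $\lambda$. The image of $P(F')$ in $P$ is therefore null, and $(*)$ gives $\II(\cdot,W^\perp)=0$.
\end{proof}

\begin{lem}\label{lem:normal}
The normalization of $Y$ is smooth, and its map to $X$ is a totally geodesic immersion.
\end{lem}

\begin{proof}
The image of $F$ in the total space $T$ is an irreducible closed analytic subset. By Lemma \ref{lem:totgeod}, the generator of the geodesic flow is tangent to its part above $Y^{\reg}$. By Lemma \ref{lem:tangent}, every complete geodesic tangent to $Y^{\reg}$ at one point is contained in $Y$.

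Let $\tilde Y$ be the preimage of $Y$ in the universal cover of $X$. Let $Y_1$ be an irreducible component of $\tilde Y$, and let $y\in Y_1$ be a regular point of $\tilde Y$. By the Cartan--Hadamard theorem, $M:=\exp_y(T_{Y_1,y})$ is a closed connected smooth submanifold. It is contained in $\tilde Y$ and has the same real dimension. So a dense open subset of $M$ is open in $\tilde Y^{\reg}$, and by continuity $M$ is complex and totally geodesic. As $M$ and $Y_1$ are irreducible and coincide near $y$, they are equal. Hence all the local branches of $Y$ are smooth and totally geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:locus}]
Let $j:M\to X$ be a totally geodesic holomorphic immersion of a compact complex manifold. Then $M$ is projective and has nonpositive sectional curvature. The induced map $P(T_M)\to P$ is finite, and it pulls back $L$ to the tautological line bundle. So an irreducible subvariety of $P(T_M)$ is null if and only if its image in $P$ is null.

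If $M$ has rank at least two, Proposition \ref{prop:dominant} gives a null subvariety of $P(T_M)$ that surjects onto $M$. Hence $j(M)\subset\pi(\Bp)$.

Conversely, let $Y$ be an irreducible component of $\pi(\Bp)$. By Lemma \ref{lem:normal}, we can take for $M$ the normalization of $Y$. Let $Z$ be a component of $\Bp$ with $\pi(Z)=Y$. It is null, and it lies in the image of $P(T_M)$ because $\hat Z^\circ\subset T_Y$. So $P(T_M)$ contains a null subvariety that surjects onto $M$. By Proposition \ref{prop:dominant}, $M$ has rank at least two.

The last assertion of the theorem is Proposition \ref{prop:dominant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frankel}]
By Liu's theorem \cite{Liu14}, a compact K\"ahler manifold of nonpositive bisectional curvature whose universal cover has no Euclidean factor has ample canonical bundle. So $X$ is projective. By Theorem \ref{thm:locus}, $\Omega_X$ fails to be almost ample exactly when $X$ has rank at least two. As the universal cover is irreducible, rank rigidity says that this happens exactly when it is symmetric of rank at least two.
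\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ample}]
The fundamental group of a compact nonpositively curved manifold of rank $k$ contains $\Z^k$ (see \cite{BE87}). So $X$ has rank one. Its universal cover is then irreducible, and $X$ is projective by Theorem \ref{thm:frankel}. A totally geodesic immersion of a compact manifold $Y$ into $X$ is injective on fundamental groups, so $Y$ has rank one too. By Theorem \ref{thm:locus}, $\Bp$ is empty.
\end{proof}

\section{The case of bisectional curvature}\label{sec:example}

In this section, we construct the manifolds of Theorem \ref{thm:example}.

Let $f:M\to C$ be a smooth projective family of curves of genus $g\geq3$ over a smooth projective curve, with nowhere vanishing Kodaira--Spencer map. One can take for $C$ a general complete intersection curve in the Satake compactification of the moduli space of curves with a level structure. The curve $C$ is hyperbolic. By To and Yeung \cite{TY11}, the surface $M$ has a K\"ahler metric of negative bisectional curvature. It is obtained by pulling back the Weil--Petersson metric under the immersion $M\to\mathcal M_{g,1}$.

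\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $X:=M\times_C\dots\times_CM\subset M^{n-1}$, with $n-1$ factors. It is a projective manifold of dimension $n$. It is aspherical, being a differentiable fiber bundle with aspherical base and fiber. Equip it with the restriction of the product metric. A tangent vector of $X$ is a tuple $v=(v_1,\dots,v_{n-1})$ of tangent vectors of $M$ with the same image in $T_C$. By the Gauss equation,
\[R(v,\bar v,w,\bar w)\leq\sum_{k=1}^{n-1}R^M(v_k,\bar v_k,w_k,\bar w_k).\]
So the bisectional curvature is nonpositive and the holomorphic sectional curvature is negative. If $v\notin T_{X/C}$, then every $v_k$ is nonzero, so $S_v>0$. In particular, the Ricci curvature is negative. Moreover, $\lambda$ is semipositive on $P$ and positive definite outside $P(T_{X/C})$. Thus Theorem \ref{thm:nak} applies, and every null subvariety is contained in $P(T_{X/C})$.

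The vectors $(v_1,0,\dots,0)$ with $v_1\in T_{M/C}$ form a line subbundle of $T$. It defines a section $Z\subset P$ of $\pi$, on which $L$ is the pull-back of $K_{M/C}$ by the first projection $X\to M$. As $n>\dim M$, we have $L^n\cdot Z=0$. So $\pi(\Bp)=X$, and $\Omega_X$ is not almost ample.

Finally, consider any K\"ahler metric on $X$. The null subvarieties do not depend on the metric, and their fibers do not span the tangent spaces. By Lemma \ref{lem:span}, the universal cover is irreducible, and it is not symmetric of noncompact type and of rank at least two. It is not a ball because $\Omega_X$ is not ample, and it is not compact because $X$ is aspherical. So it is not symmetric.
\end{proof}

\end{document}
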